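\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{mainagain}{Theorem 1.1}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\Hyp}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CK}{\mathcal K}
\newcommand{\CW}{\mathcal W}
\newcommand{\CE}{\mathcal E}
\newcommand{\Hull}{\mathcal C}
\newcommand{\bone}{b_1^{(2)}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\pr}{pr}

\title[Rank and Rigidity at Critical Exponent Two]{Rank and Rigidity of Hyperbolic Manifolds \\ with Critical Exponent Two}
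\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The rank of a group is the size of its smallest generating set. White \cite{white} showed that the rank of the fundamental group of a closed hyperbolic $3$-manifold bounds its injectivity radius. It does not bound the volume, since the cyclic covers of a manifold fibering over the circle have bounded rank. Biringer \cite{biringer} computed the rank of thick fibered manifolds of fixed fiber genus and large volume. Biringer and Souto \cite{bs1,bs2} went on to show that these examples are typical: a thick closed hyperbolic $3$-manifold of bounded rank can only be large because it contains long products of a surface with an interval.

Much less is known in higher dimensions. There are hyperbolic $5$-manifolds that fiber over the circle \cite{imm}, and already in dimension $4$ a finitely generated Kleinian group need not be finitely presented \cite{kp}. In this note we show that the three-dimensional picture reappears, in every dimension, when the group grows no faster than a $3$-manifold group does.

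Let $M=\Hyp^n/\Gamma$ be a complete hyperbolic manifold, $n\geq 3$, with convex core $\CC(M)$. The \emph{critical exponent} of $\Gamma$ is
$$\delta(\Gamma)=\inf\Big\{s>0 \ : \ \sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma x)}<\infty\Big\}.$$
It is at most $2$ if $n=3$, and it equals $2$ for the fiber group of a fibered hyperbolic $3$-manifold. Our first result says that this value characterizes such fibers.

\begin{theorem}\label{main}
Let $M$ be a non-elementary hyperbolic $n$-manifold, and let $N$ be a nontrivial, finitely generated, normal subgroup of infinite index in $\pi_1(M)$. Then $\delta(N)\geq 2$. Equality holds if and only if $\CC(M)$ is a totally geodesic $3$-manifold of finite volume without boundary, and in that case $N$ is a virtual fiber group of $\CC(M)$.
\end{theorem}

Here a \emph{virtual fiber group} is a subgroup that contains, with finite index, the fiber group of some finite cover fibering over the circle. Note that $M$ is not assumed to be geometrically finite, thick, or even to have finitely generated fundamental group.

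Theorem \ref{main} comes from a lower bound for rank. Informally, a point of $M$ is \emph{$\epsilon$-wide} if it is $\epsilon$-thick and the loops of length at most $1/\epsilon$ based there are $\epsilon$-far from preserving a $3$-dimensional subspace; see Definition \ref{wide}. Write $\bone$ for the first $L^2$-Betti number, which is at most $\rank-1$ for an infinite group.

\begin{theorem}\label{widethm}
Given $n$ and $\epsilon$ there is a constant $C$ with the following property. If $M=\Hyp^n/\Gamma$ has $\Gamma$ finitely generated and $\delta(\Gamma)\leq 2$, then the $\epsilon$-wide points of $M$ can be covered by at most $C\,\bone(\Gamma)\leq C\rank(\Gamma)$ balls of radius $1$.
\end{theorem}

We give three more applications. The first identifies the manifolds with $\delta\leq 2$ whose rank fails to grow in finite covers.

\begin{theorem}\label{towers}
Let $M=\Hyp^n/\Gamma$ be non-elementary, with $\Gamma$ finitely generated and $\delta(\Gamma)\leq 2$. The following are equivalent.
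\begin{enumerate}
\item $M$ has finite covers of arbitrarily large degree and bounded rank.
\item $\bone(\Gamma)=0$.
\item $\CC(M)$ is a totally geodesic $3$-manifold of finite volume without boundary.
\end{enumerate}
\end{theorem}

The second concerns degenerate ends. Say that $M$ has \emph{bounded geometry} if its injectivity radius has a positive lower bound on $M$ and an upper bound on $\CC(M)$.

\begin{theorem}\label{ends}
Let $M=\Hyp^n/\Gamma$, with $\Gamma$ finitely generated and $\delta(\Gamma)\leq 2$. Suppose that $x_i\in M$ leaves every compact set and that $(M,x_i)$ converges geometrically to $\Hyp^n/\Gamma_\infty$.
\begin{enumerate}
\item The limit set of $\Gamma_\infty$ is contained in a round $2$-sphere.
\item If $M$ has bounded geometry and $x_i\in\CC(M)$, then the limit set of $\Gamma_\infty$ is a round $2$-sphere. The convex hull of the limit set of $\Gamma$, seen from $x_i$, converges to the copy of $\Hyp^3$ that this sphere bounds.
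\end{enumerate}
\end{theorem}

The third is a version in all dimensions of the Covering Theorem of Thurston and Canary \cite{canary}, the result on which the rank computation in \cite{biringer} rests.

\begin{theorem}\label{covering}
Let $M$ be a closed hyperbolic $n$-manifold, and let $H\subset\pi_1(M)$ be a finitely generated subgroup such that $\delta(H)\leq 2$ and $\Hyp^n/H$ has bounded geometry. Then either $H$ is convex cocompact, or $H$ is a virtual fiber group of a closed, totally geodesic $3$-manifold immersed in $M$.
\end{theorem}

It is well known that a small critical exponent produces $L^p$-cohomology; see Pansu \cite{pansu}, Shalom \cite{shalom} and Bourdon--Martin--Valette \cite{bmv}. That method gives $\bone>0$ when $\delta<2$, and the point of the theorems above is that they hold at $\delta=2$. The classical rigidity theorems for the critical exponent, such as those of Bowen \cite{bowen}, Bonk--Kleiner \cite{bk1} and Kapovich \cite{kapovich}, compare $\delta$ with a topological or homological dimension. No such dimension is given here. For convex cocompact groups, the closest results to Theorem \ref{towers} come from the theory of conformal dimension \cite{kl,bk2}. The translation invariant measures that appear in our proof have a counterpart there in the splitting theorem of David and Eriksson-B\'ique \cite{de}, although we do not use that theory.

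We should also say what is not proved. Our method needs short loops, and gives no information about regions of the convex core where the injectivity radius is large. We do not know how to remove the bounded geometry assumption from Theorems \ref{ends}(2) and \ref{covering}, and we do not prove that manifolds with $\delta\leq 2$ are tame. For much smaller exponents, Liu and Wang \cite{lw} have shown that finitely generated groups are convex cocompact.

Here is the idea behind Theorem \ref{widethm}. A smooth function on $\partial\Hyp^n$ induces a function on an orbit of $\Gamma$, whose gradient has size $e^{-r}$ at distance $r$ from the basepoint. When $\delta=2$ this may just fail to be square summable. On the other hand, there is then an invariant conformal density of dimension $2$, and the Dirichlet integral with respect to it looks the same at all scales. We correct the function one scale at a time, each time lowering this integral. The only thing that can prevent a definite gain is that the density is invariant under a line of translations, and this forces the short loops to preserve a copy of $\Hyp^3$. Since the total gain is finite, each wide point gives a function of bounded energy, and these functions account for a definite amount of $L^2$-cohomology per point.

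Section \ref{prelims} collects background. In Section \ref{symmetric} we study the densities that have translational symmetry, and in Section \ref{counting} we bound the number of points at which a density is far from having any. Theorems \ref{main}--\ref{towers} are proved in Section \ref{proofs}, and Theorems \ref{ends} and \ref{covering} in Section \ref{endsandcovers}. The correction procedure is carried out in an appendix.

\section{Preliminaries}\label{prelims}

All Kleinian groups below are discrete and torsion free, and $\Lambda(\Gamma)$ denotes the limit set. We use the upper half space model $\Hyp^n=\BR^{n-1}\times(0,\infty)$, write $z=(\xi_z,t_z)$ for a point, and set $o=(0,1)$.

We say that $(M,x_i)$ \emph{converges geometrically} to $\Hyp^n/\Gamma_\infty$ if the injectivity radii at the $x_i$ are bounded below and there are isometries $g_i$, taking lifts of $x_i$ to $o$, such that $g_i\Gamma g_i^{-1}\to\Gamma_\infty$ as closed subsets of $\Isom(\Hyp^n)$. Two elementary facts will be used often. If $a$ is loxodromic with translation length $\ell$, and $x$ is at distance $r$ from its axis, then
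\begin{equation}\label{axis}
\sinh\big(\tfrac12 d(x,ax)\big)\geq\cosh(r)\sinh(\tfrac12\ell).
\end{equation}
Also, a non-elementary Kleinian group contains a pair of loxodromics that play ping-pong. Every pair of isometries close enough to such a \emph{Schottky pair} again consists of loxodromics and freely generates a free group.

Suppose that $\Gamma\subset\Isom(\Hyp^3)$ is a finitely generated, non-elementary Kleinian group. Then $\Hyp^3/\Gamma$ has a compact core \cite{scott}, and we need the following results.
\begin{itemize}
\item (Lott--L\"uck \cite{ll}.) We have $\bone(\Gamma)=-\chi(\Gamma)$. This vanishes exactly when $\Hyp^3/\Gamma$ has finite volume.
\item (Hempel--Jaco \cite{hj}.) If $N\subset\Gamma$ is a non-cyclic, finitely generated, normal subgroup of infinite index, then the compact core or a double cover of it fibers over the circle, and $N$ has finite index in the fiber group.
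\item (Tameness \cite{agol,cg} and the Covering Theorem \cite{canary}.) If $\Hyp^3/\Gamma$ is closed, each finitely generated subgroup of $\Gamma$ is convex cocompact or a virtual fiber group.
\end{itemize}

\begin{example}\label{fiber}
Let $N$ be the fiber group of a fibered hyperbolic $3$-manifold of finite volume. The bottom of the spectrum of the infinite cyclic cover $\Hyp^3/N$ is zero, so $\delta(N)=2$ by \cite{sullivan2}. If the fibered manifold is closed and contains an embedded totally geodesic surface, it can be bent along that surface into $\Hyp^4$, see \cite{jm}. For small bending angles the group stays convex cocompact, with critical exponent close to $2$, but it no longer preserves a copy of $\Hyp^3$. So the rigidity in Theorems \ref{main} and \ref{towers} fails for every threshold larger than $2$.
\end{example}

\subsection{Conformal Densities}
Let $b_\xi$ be the Busemann function of $\xi\in\partial\Hyp^n$, vanishing at $o$ and decreasing towards $\xi$. In this paper a \emph{density} always means a conformal density of dimension $2$. This is a family $\mu=(\mu_x)_{x\in\Hyp^n}$ of nonzero finite measures on $\partial\Hyp^n$ with
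$$d\mu_x(\xi)=e^{-2b_\xi(x)}\,d\mu_o(\xi).$$
Isometries act by $(g\mu)_x=g_*\mu_{g^{-1}x}$. The \emph{mass function} $w(x)=\mu_x(\partial\Hyp^n)$ satisfies $w(x)\leq e^{2d(x,y)}w(y)$, and is invariant under any isometry that preserves $\mu$. We call $\mu$ \emph{normalized} if $w(o)=1$. Normalized densities correspond to probability measures on $\partial\Hyp^n$, and form a compact space in the weak topology.

\begin{lemma}[Patterson, Sullivan]\label{existence}
A non-elementary Kleinian group $\Gamma$ with $\delta(\Gamma)\leq2$ preserves a density. If its convex core is noncompact, the density can be taken to be supported on $\Lambda(\Gamma)$.
\end{lemma}

\begin{proof}
If $\delta=2$, use the Patterson--Sullivan density \cite{sullivan1}. If $\delta<2$, the quotient is noncompact, since $n\geq 3$. Choose $y_i\in\Hyp^n$ with $d(o,\Gamma y_i)\to\infty$, inside the convex hull of $\Lambda(\Gamma)$ if possible. The measures
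$$\Big(\sum_\gamma e^{-2d(o,\gamma y_i)}\Big)^{-1}\sum_\gamma e^{-2d(x,\gamma y_i)}\,\mathrm{Dirac}_{\gamma y_i}$$
on $\Hyp^n\cup\partial\Hyp^n$ then subconverge to the required density.
\end{proof}

To a density $\mu$ we associate the Radon measure
$$d\sigma^\mu(\xi)=(1+|\xi|^2)^2\,d\mu_o(\xi)$$
on $\BR^{n-1}=\partial\Hyp^n\setminus\{\infty\}$. For $z\in\Hyp^n$, let $A_z$ be the isometry extending $\xi\mapsto(\xi-\xi_z)/t_z$; it takes $z$ to $o$. The formula for Busemann functions in the upper half space gives, on $\BR^{n-1}$,
\begin{equation}\label{rescale}
d\mu_z(\xi)=\Big(\frac{t_z}{t_z^2+|\xi-\xi_z|^2}\Big)^2d\sigma^\mu(\xi),
\qquad \sigma^{A_z\mu}=t_z^{-2}(A_z)_*\sigma^\mu .
\end{equation}
In particular, Euclidean balls satisfy
\begin{equation}\label{upper}
\sigma^\mu\big(B(\xi_z,At_z)\big)\leq(1+A^2)^2\,t_z^2\,w(z)\qquad\text{for all } z \text{ and all } A>0.
\end{equation}

\subsection{The First $L^2$-Betti Number}
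We refer to \cite{luck} for this material. Let an infinite group $\Gamma$ act freely on a connected graph with finitely many orbits of vertices and edges. Write $Z$ and $E$ for the vertex and edge sets, orient the edges invariantly, and let $\mathcal D\subset\ell^2(E)$ be the space of square summable coboundaries $dF$ of functions $F:Z\to\BR$. Then
$$\bone(\Gamma)=\dim_\Gamma\big(\mathcal D\,/\,\overline{d\,\ell^2(Z)}\big),$$
where $\dim_\Gamma$ is von Neumann dimension. This number is at most $\rank(\Gamma)-1$, and is multiplied by the index on passing to a subgroup of finite index.

The dimension of the closure of the image of a bounded equivariant map is at most that of its domain. If $\Gamma$ freely permutes an orthonormal basis of a Hilbert space, with orbit representatives $e_1,\ldots,e_k$, then a closed invariant subspace $V$ has
\begin{equation}\label{trace}
\dim_\Gamma V=\sum_{i}\|\pr_V e_i\|^2 .
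\end{equation}

\section{Symmetric Densities}\label{symmetric}

\begin{definition}
A \emph{line of translations} is a conjugate in $\Isom(\Hyp^n)$ of the one-parameter group $(\xi,t)\mapsto(\xi+sv,t)$, where $v\neq0$. A density is \emph{symmetric} if it is invariant under some line of translations.
\end{definition}

Any two lines of translations are conjugate under the stabilizer of $o$, which is compact. So the symmetric normalized densities form a closed set. The basic example is the family of visual measures on a round $2$-sphere. We will show that a symmetric density can only be invariant under a group that is essentially three-dimensional.

\begin{lemma}[Mass on a Subspace]\label{mass}
Let $\mu$ be a density with mass function $w$, and let $P\subset\Hyp^n$ be a totally geodesic subspace of dimension $j\geq 1$. Then the Laplacian of $w|_P$ satisfies
$$\Delta_Pw\leq(6-2j)\,w,$$
with equality if and only if $\mu$ is supported in $\partial P$. If $j=3$ and $w|_P$ is constant, the support of $\mu$ is exactly $\partial P$.
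\end{lemma}

\begin{proof}
The Hessian of $b=b_\xi$ is $\langle\cdot,\cdot\rangle-db\otimes db$. Writing $\nabla^P$ for the gradient along $P$, we get
$$\Delta_P\,e^{-2b}=\big(6\,|\nabla^Pb|^2-2j\big)\,e^{-2b}.$$
Now $|\nabla^Pb|\leq1$, with equality exactly when $\xi\in\partial P$. Integrating against $\mu_o$ gives the first statement. If $j=3$ and $w|_P$ is constant, it follows that $\mu$ is supported in $\partial P$. Then $w|_P$ is the Poisson integral of $\mu$, and a positive harmonic function determines its boundary measure. So $\mu$ is a multiple of the visual measure of $\partial P$.
\end{proof}

We will use a theorem of Di Scala and Olmos \cite{do}: a connected Lie subgroup of $\Isom(\Hyp^n)$ either has a fixed point in $\Hyp^n$, or has all of its orbits contained in horospheres with a common center, or has a unique totally geodesic orbit, of positive dimension.

\begin{prop}[Symmetry Forces Dimension Three]\label{forces}
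Suppose that a non-elementary Kleinian group $\Gamma$ preserves a symmetric density $\mu$. Then $\Lambda(\Gamma)$ is contained in a round $2$-sphere. If $\mu$ is supported on $\Lambda(\Gamma)$, then $\Lambda(\Gamma)$ is a round $2$-sphere.
\end{prop}

\begin{proof}
The stabilizer of $\mu$ is a closed subgroup of $\Isom(\Hyp^n)$. Its identity component $G$ is normalized by $\Gamma$ and contains a line of translations, so it has no fixed point in $\Hyp^n$. Since $\Gamma$ fixes no point of $\partial\Hyp^n$, the group $G$ contains lines of translations with different fixed points, and so its orbits do not lie in horospheres with a common center. Hence $G$ has a unique totally geodesic orbit $P$. By uniqueness $\Gamma$ preserves $P$, so $\Lambda(\Gamma)\subset\partial P$.

The mass function is $G$-invariant, and therefore constant on $P$. Lemma \ref{mass} gives $\dim P\leq3$. If $\mu$ is supported on $\Lambda(\Gamma)$ we are in the equality case of that lemma, so $\dim P=3$ and the support of $\mu$ is all of $\partial P$.
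\end{proof}

The absence of symmetry will be used in the following form.

\begin{lemma}[Test Functions]\label{test}
Let $\CK$ be a compact set of normalized densities, none of which is symmetric. Then there are $R\geq2$ and smooth functions $\psi_1,\ldots,\psi_q$, supported in $B(0,R)\subset\BR^{n-1}$, such that
\begin{equation}\label{detect}
\sum_{k=1}^q\Big(\int\langle v,\nabla\psi_k\rangle\,d\sigma^\nu\Big)^2\geq|v|^2
\end{equation}
for all $\nu\in\CK$ and $v\in\BR^{n-1}$. In particular, $\sigma^\nu(B(0,R))$ has a positive lower bound on $\CK$.
\end{lemma}

\begin{proof}
Fix $\nu\in\CK$ and a unit vector $v$. If the distributional derivative $\partial_v\sigma^\nu$ were zero, then $\sigma^\nu$ would be invariant under the translations in the direction $v$. These also preserve the atom of $\nu$ at $\infty$, so $\nu$ would be symmetric. Hence some compactly supported smooth $\psi$ has $\int\langle v,\nabla\psi\rangle\,d\sigma^\nu>1$. This inequality holds in a neighborhood of $(\nu,v)$, and finitely many such neighborhoods cover all pairs.
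\end{proof}

\section{Counting Regular Points}\label{counting}

Throughout this section, fix $0<\epsilon<1$ and a compact set $\CK$ of normalized densities, none of which is symmetric.

\begin{definition}
A density $\mu$ is \emph{$\CK$-regular at $z\in\Hyp^n$} if $g\mu/w(z)\in\CK$ for every isometry $g$ with $gz=o$.
\end{definition}

The analytic part of our argument is the following statement, which involves no group. It is proved in Appendix \ref{appendix}. We write $|z|$ for the Euclidean norm of a point in the upper half space.

\begin{prop}[Functions of Bounded Energy]\label{energy}
Let $Z\subset\Hyp^n$ be an $\epsilon$-separated set, and let $\mu$ be a density that is $\CK$-regular at every point of $Z$. Then there is a function $F:Z\to\BR$ such that
\begin{enumerate}
\item $|F(z)-1|\leq\frac18$ when $|z|\leq1$, and $|F(z)|\leq\frac18$ when $|z|\geq4$;
\item for every $L$ there is a constant $C=C(n,\CK,\epsilon,L)$ with
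$$\sum_{\substack{z,z'\in Z\\ d(z,z')\leq L}}w(z)\,|F(z)-F(z')|^2\leq C\,w(o).$$
\end{enumerate}
\end{prop}

We now turn these functions into a lower bound for $\bone$.

\begin{prop}[Few Regular Points]\label{few}
Let $\Gamma$ be a finitely generated Kleinian group preserving a density $\mu$. Suppose that $x_1,\ldots,x_m\in\Hyp^n$ project to a $1$-separated subset of $\Hyp^n/\Gamma$, and that for each $j$:
\begin{enumerate}
\item every nontrivial element of $\Gamma$ moves $x_j$ at least $\epsilon$;
\item there are $a_j,b_j\in\Gamma$ that freely generate a free group and move $x_j$ at most $1/\epsilon$, and $a_j$ has translation length at least $\epsilon$;
\item $\mu$ is $\CK$-regular at $x_j$.
\end{enumerate}
Then $m\leq C\,\bone(\Gamma)$, where $C$ depends only on $n$, $\CK$ and $\epsilon$.
\end{prop}

\begin{proof}
In this proof, constants depend only on $n,\CK,\epsilon$. The set $Z=\bigcup_j\Gamma x_j$ is $\epsilon$-separated, and $\mu$ is $\CK$-regular at each of its points. Let $E_0$ be the set of edges from $\gamma x_j$ to $\gamma a_jx_j$ and from $\gamma x_j$ to $\gamma b_jx_j$, for all $\gamma$ and $j$. Then $(Z,E_0)$ is a forest of $4$-valent trees. As $\Gamma$ is finitely generated, we can add finitely many orbits of edges to get a connected graph $(Z,E)$. Let $\mathcal D\subset\ell^2(E)$ be as in Section \ref{prelims}.

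The mass function $w$ is constant on the vertices of each tree of the forest. Give each edge $e\in E_0$ the corresponding weight $w(e)$, and equip $\ell^2(E_0)$ with the norm $\|v\|_w^2=\sum w(e)v(e)^2$. Define
$$\Phi:\mathcal D\to\ell^2(E_0)$$
by restricting to $E_0$ and then projecting to the orthogonal complement of $d\,\ell^2(Z)$. This projection acts on each tree separately. The map $\Phi$ is bounded and equivariant, and it vanishes on $d\,\ell^2(Z)$. So the closure $V$ of its image has $\dim_\Gamma V\leq\bone(\Gamma)$.

For $e\in E_0$, let $\hat e$ be the unit vector supported on $e$. The number $\|\pr_V\hat e\|_w$ depends only on the orbit of $e$. By \eqref{trace}, it is enough to find for each $j$ an edge $e$ of type $a_j$ for which this number is bounded below.

Fix $j$ and write $x=x_j$, $a=a_j$. Choose coordinates in which $a$ has attracting fixed point $0$ and repelling fixed point $\infty$, and $o$ is the point of the axis closest to $x$. Then $|a^kx|=e^{-k\ell}$, where $\ell\geq\epsilon$ is the translation length. By \eqref{axis} the distance $d(o,x)$ is bounded, so $w(o)\leq Cw(x)$. Let $F$ be given by Proposition \ref{energy}. The edges of $E$ have finitely many lengths and $w$ takes finitely many values on $Z$, so $dF\in\mathcal D$. Set $v=\Phi(dF)$. The edges of $E_0$ have length at most $1/\epsilon$, and hence
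\begin{equation}\label{vnorm}
\|v\|_w^2\leq\|dF|_{E_0}\|^2_w\leq Cw(x).
\end{equation}

Let $T$ be the tree containing $x$. Its edges have weight $w(x)$, so the unweighted $\ell^2$-norm of $dF$ on $T$ is bounded. On a $4$-valent tree, the coboundary operator on $\ell^2$ is bounded below. Therefore $v=d(F-u)$ on $T$, where $u$ is a function of bounded $\ell^2$-norm. In particular $|u|>\frac18$ at only boundedly many vertices. So there are bounded $k,k'\geq0$ such that $|a^{-k'}x|\geq4$ and $|u|\leq\frac18$ at both $a^kx$ and $a^{-k'}x$. By Proposition \ref{energy}(1),
$$(F-u)(a^kx)-(F-u)(a^{-k'}x)\geq\tfrac12 .$$
It follows that one of the $k+k'$ edges $e$ between these two vertices has $|v(e)|\geq c$, for a constant $c>0$. Since $v\in V$, we conclude from \eqref{vnorm} that
$$\|\pr_V\hat e\|_w^2\geq\frac{\langle v,\hat e\rangle_w^2}{\|v\|_w^2}=\frac{w(x)\,v(e)^2}{\|v\|_w^2}\geq\frac{c^2}{C}.\qedhere$$
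\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

We begin with the definition promised in the introduction, and then prove Theorems \ref{widethm} and \ref{towers}.

\begin{definition}\label{wide}
Let $x\in M=\Hyp^n/\Gamma$ have lift $\tilde x$. Then $x$ is \emph{$\epsilon$-wide} if $\inj_M(x)\geq\epsilon$ and there are $\gamma_1,\ldots,\gamma_5\in\Gamma$ such that
\begin{itemize}
\item each $\gamma_i$ moves $\tilde x$ at most $1/\epsilon$ and has translation length at least $\epsilon$;
\item every round $2$-sphere in $\partial\Hyp^n$ is at distance at least $\epsilon$, in the visual metric at $\tilde x$, from the attracting fixed point of some $\gamma_i$.
\end{itemize}
\end{definition}

Attracting fixed points are dense in the limit set of a non-elementary group, and four points that are not on a circle lie on a unique round $2$-sphere. So if $\Lambda(\Gamma)$ is not contained in a round $2$-sphere, each point of $M$ is $\epsilon$-wide for some $\epsilon>0$.

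\begin{proof}[Proof of Theorem \ref{widethm}]
Let $\CW$ be the set of $5$-tuples of isometries that satisfy the two conditions of Definition \ref{wide} with $\tilde x=o$, and that generate a group whose nontrivial elements all move $o$ at least $2\epsilon$. These conditions are closed, so $\CW$ is compact. Each tuple in $\CW$ generates a discrete group whose limit set lies in no round $2$-sphere. (The proof of Proposition \ref{forces} and the existence of Schottky pairs do not require this group to be torsion free.)

Let $\CK$ be the set of normalized densities that are invariant under all entries of some tuple in $\CW$. It is compact, and by Proposition \ref{forces} it contains no symmetric density. For each tuple in $\CW$, some pair of words in its entries is a Schottky pair, and the same words work for nearby tuples. By compactness there is $\epsilon'\in(0,\min(\epsilon,1))$ such that every tuple in $\CW$ generates a group containing a pair as in Proposition \ref{few}(2), at the point $o$ and with constant $\epsilon'$.

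Now let $\Gamma$ be as in the theorem. We may assume that $M$ has an $\epsilon$-wide point, so $\Gamma$ is non-elementary and preserves a density $\mu$ by Lemma \ref{existence}. Any lift of an $\epsilon$-wide point satisfies the three conditions of Proposition \ref{few} for $\CK$ and $\epsilon'$. So a maximal $1$-separated set of $\epsilon$-wide points has at most $C\,\bone(\Gamma)$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{towers}]
A subgroup of index $d$ has rank greater than $d\,\bone(\Gamma)$, so (1) implies (2). The Virtual Fibering Theorem \cite{agol2,wise} shows that (3) implies (1).

Assume (2). By Theorem \ref{widethm} there are no $\epsilon$-wide points for any $\epsilon$, so $\Lambda(\Gamma)$ lies in a round $2$-sphere. The smallest subspace $P$ with $\Lambda(\Gamma)\subset\partial P$ is then $\Gamma$-invariant and has dimension $2$ or $3$. The action of $\Gamma$ on $P$ is free and properly discontinuous, and if $\dim P=2$ we can extend it to $\Hyp^3$. Since $\bone(\Gamma)=0$, the resulting hyperbolic $3$-manifold has finite volume. This excludes $\dim P=2$, and shows that $\CC(M)=P/\Gamma$.
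\end{proof}

\begin{mainagain}
Let $M$ be a non-elementary hyperbolic $n$-manifold, and let $N$ be a nontrivial, finitely generated, normal subgroup of infinite index in $\pi_1(M)$. Then $\delta(N)\geq 2$. Equality holds if and only if $\CC(M)$ is a totally geodesic $3$-manifold of finite volume without boundary, and in that case $N$ is a virtual fiber group of $\CC(M)$.
\end{mainagain}

\begin{proof}
Write $M=\Hyp^n/G$. As $N$ is infinite and normal, $\Lambda(N)=\Lambda(G)$. If $\CC(M)$ is as described then $\delta(N)\leq2$. So it suffices to assume that $\delta(N)\leq2$ and to deduce all of the conclusions.

Suppose that $\Lambda(N)$ lies in no round $2$-sphere. Then $\Hyp^n/N$ has an $\epsilon$-wide point for some $\epsilon$. Its orbit under the infinite deck group $G/N$ is an unbounded set of $\epsilon$-wide points, which contradicts Theorem \ref{widethm}. Hence, as in the last proof, $G$ preserves a subspace $P$ of dimension $2$ or $3$, and we can regard it as a Kleinian group in $\Isom(\Hyp^3)$.

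The manifold $\Hyp^3/N$ has infinite volume, so $\chi(N)<0$. Euler characteristic is multiplicative in finite covers, so the finite subgroups of $G/N$ have order at most $|\chi(N)|$. As $G/N$ is infinite, it cannot be locally finite. Thus $N$ has infinite index in some finitely generated $G'\subset G$. The theorem of Hempel and Jaco gives $\chi(G')=0$, so $\Hyp^3/G'$ has finite volume, and then so does $\Hyp^3/G$. Therefore $\dim P=3$ and $\CC(M)=P/G$. Applying the same theorem to $G$ shows that $N$ is a virtual fiber group, and $\delta(N)=2$ by Example \ref{fiber}.
\end{proof}

\section{Ends and Covers}\label{endsandcovers}

\begin{proof}[Proof of Theorem \ref{ends}]
Suppose that $\Lambda(\Gamma_\infty)$ lies in no round $2$-sphere. Then $\Gamma_\infty$ contains five loxodromics whose attracting fixed points lie on no round $2$-sphere. Approximating them, we see that for some $\epsilon>0$ and all large $i$ the point $x_i$ is $\epsilon$-wide. This contradicts Theorem \ref{widethm} and proves (1).

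For (2), say that $\inj\geq\epsilon$ on $M$ and $\inj\leq L$ on $\CC(M)$. The group $\Gamma$ has no parabolics and its convex core is noncompact, so it is non-elementary. Let $\mu$ be an invariant density supported on $\Lambda(\Gamma)$. Let $g_i$ be the isometries given by geometric convergence, and set $\Gamma_i=g_i\Gamma g_i^{-1}$. After passing to a subsequence, $\Lambda(\Gamma_i)$ has a Hausdorff limit $\Lambda_\infty$, and the normalizations of the densities $g_i\mu$ converge to a density $\nu$. This density is $\Gamma_\infty$-invariant and supported on $\Lambda_\infty$. The nontrivial elements of $\Gamma_\infty$ have translation length at least $2\epsilon$.

We claim that $\Lambda_\infty=\Lambda(\Gamma_\infty)$. Fixed points of loxodromics vary continuously, so $\Lambda(\Gamma_\infty)\subset\Lambda_\infty$. Conversely, let $\xi\in\Lambda_\infty$. The ray from $o$ to $\xi$ is a limit of rays in the convex hulls of the $\Lambda(\Gamma_i)$, so each of its points is moved at most $2L$ by a nontrivial element of $\Gamma_\infty$. By \eqref{axis}, each of its points is within a bounded distance of an axis of $\Gamma_\infty$. Endpoints of these axes accumulate at $\xi$, which proves the claim.

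Next, $\Gamma_\infty$ is non-elementary. Indeed, take a nontrivial $\gamma\in\Gamma_\infty$ and $\gamma_i\in\Gamma_i$ with $\gamma_i\to\gamma$. The set $\Lambda(\Gamma_i)$ contains a point not fixed by $\gamma_i$. A power of $\gamma_i$ moves this point into a compact set that is independent of $i$ and misses the fixed points of $\gamma$. So $\Lambda_\infty$ has at least three points.

Suppose that $\nu$ is not symmetric. Then it has a compact neighborhood $\CK$, invariant under the stabilizer of $o$, that contains no symmetric density. For large $i$, the density $\mu$ is $\CK$-regular at the lifts of $x_i$. Approximating a Schottky pair in $\Gamma_\infty$ gives the remaining hypothesis of Proposition \ref{few} at these points, with a constant independent of $i$. This is impossible, since infinitely many of the $x_i$ are $1$-separated. So $\nu$ is symmetric, and Proposition \ref{forces} shows that $\Lambda(\Gamma_\infty)$ is a round $2$-sphere. Every subsequential limit of $\Lambda(\Gamma_i)$ is this sphere, so the convex hulls converge as claimed.
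\end{proof}

We turn to Theorem \ref{covering}. Write $M=\Hyp^n/G$, and assume that the subgroup $H$ is not convex cocompact. Let $\Hull$ be the convex hull of $\Lambda(H)$, fix $y_0\in\Hull$, and define the \emph{depth} of $y\in\Hyp^n$ to be $D(y)=d(y,Hy_0)$. Because $G$ is cocompact, the approximation in Theorem \ref{ends} becomes exact for short loops.

\begin{lemma}[Deep Points Are Three-Dimensional]\label{deep}
There are constants $r$ and $D_0$ such that for each $y\in\Hull$ with $D(y)\geq D_0$, some $3$-dimensional subspace $P_y$ has the following properties.
\begin{enumerate}
\item The elements of $H$ that move $y$ at most $r+2$ preserve $P_y$. The fixed points of the nontrivial elements that move $y$ at most $r$ do not lie on a circle.
\item The $G$-orbit of $P_y$ is locally finite.
\item Inside the ball of radius $10$ about $y$, each point of $\Hull$ is within $\frac12$ of $P_y$ and each point of $P_y$ is within $\frac12$ of $\Hull$.
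\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ bound the injectivity radius on $\Hull/H$. By \eqref{axis}, there is $r_0$ such that a point moved at most $2L$ by a nontrivial element of $G$ lies within $r_0$ of its axis. Set $r=2L+2r_0+3$.

Suppose that the conclusion fails along a sequence $y_i\in\Hull$ with $D(y_i)\to\infty$. Passing to a subsequence, choose $g_i\in G$ such that $g_iy_i\to y_\infty$ and $g_iHg_i^{-1}\to H_\infty\subset G$. As $G$ is discrete, any given element of $G$ lies in $g_iHg_i^{-1}$ for all large $i$ if it lies in $H_\infty$, and for no large $i$ otherwise. By Theorem \ref{ends}, the sets $g_i\Hull$ converge to a $3$-dimensional subspace $P\ni y_\infty$ that is preserved by $H_\infty$. Each point of $P$ is moved at most $2L$ by a nontrivial element of $H_\infty$.

Let $p\in P$. We claim that the fixed points of the nontrivial elements of $H_\infty$ that move $p$ at most $r-1$ do not lie on a circle. Otherwise, their axes lie in a plane $Q\subset P$. Pick $p'\in P$ with $d(p,p')=r_0+1$ and $d(p',Q)\geq r_0+1$. A nontrivial element that moves $p'$ at most $2L$ moves $p$ at most $r-1$, and its axis is not in $Q$. This contradiction proves the claim.

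By the claim, a $G$-translate of $P$ that meets a compact set is determined by a collection of elements of $G$ that move a point of that set at most $r$. There are only finitely many such elements, so the $G$-orbit of $P$ is locally finite. It follows that $g_i^{-1}P$ has all three properties at $y_i$ for large $i$, which is a contradiction.
\end{proof}

Property (1) determines $P_y$. It also shows that $P_{hy}=hP_y$ for $h\in H$, and that $P_y=P_{y'}$ whenever both are defined and $d(y,y')\leq1$.

\begin{proof}[Proof of Theorem \ref{covering}]
Let $X\subset\Hull$ be the image of a Cayley graph of $H$, with vertex set $Hy_0$ and geodesic edges. We may increase $D_0$ so that $D\leq D_0$ on $X$. Since $\Hull/H$ is noncompact, $\Hull$ contains a ray along which $D\to\infty$, and $P_y$ is eventually constant along this ray. Call its value $P$. By Lemma \ref{deep}(2), the stabilizer $G_P$ of $P$ in $G$ acts cocompactly on $P$. Let $H_P$ be the subgroup of $H\cap G_P$ that preserves the orientation of $P$, and set $W=P/H_P$. Local finiteness also shows that $D$ descends to a proper function on $W$. Our goal is to find a virtual fiber group inside $H_P$.

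Let $U$ be the set of $p\in P$ such that $D(p)\geq D_0+10$ and $P_y=P$ for some $y\in\Hull$ with $d(p,y)\leq\frac12$. This set is closed and $H_P$-invariant, and $D$ is unbounded on it. By Lemma \ref{deep}(3) and the local constancy of $P_y$, any point of $P$ that has depth at least $D_0+10$ and lies within distance $1$ of $U$ belongs to $U$. So $D=D_0+10$ on the frontier of $U$ in $P$. Thus $U/H_P$ is a noncompact closed subset of $W$ with compact frontier.

Let $\pi:\Hyp^n\to P$ be the nearest point projection. We claim that $\pi(X)$ misses $U$. Suppose that $x\in X$ and $p=\pi(x)\in U$, and let $y$ be as in the definition of $U$. The segment $[p,x]$ is perpendicular to $P$ and has length at least $10$. Its point at distance $5$ from $p$ is within $\frac12$ of $[y,x]\subset\Hull$. This contradicts Lemma \ref{deep}(3). Now $\pi(X)$ is path connected and $H_P$-invariant, so some component of $W\setminus(U/H_P)$ carries all of $\pi_1(W)$.

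Changing $U/H_P$ inside a compact set, we can replace it by a codimension zero submanifold with compact boundary. Compress the boundary in $W$ as far as possible, and use the irreducibility of $W$ to discard spheres. This is again a compactly supported change, and it makes the boundary incompressible. Let $W'$ be a noncompact component of the result, and let $J=\pi_1(W')\subset H_P$.

The group $J$ is finitely generated. To see this, note that by the claim there is a compact connected submanifold $K\subset W'$, containing $\partial W'$, such that $K\cup(W\setminus W')$ carries $\pi_1(W)$. The surface $\partial W'$ splits $\pi_1(W)$ as a graph of groups in which $J$ is a vertex group. The image $J'$ of $\pi_1(K)$ in $J$ contains the adjacent edge groups. By the normal form theorem, replacing $J$ with $J'$ gives a subgroup of $\pi_1(W)$ whose intersection with $J$ is $J'$. This subgroup is all of $\pi_1(W)$, so $J=J'$.

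On the other hand, $J$ is not convex cocompact. By Lemma \ref{deep}(1), there are essential loops of bounded length through all points of $W'$ outside a compact set. By \eqref{axis}, their geodesic representatives leave every compact subset of $W$. Hence $J$ is a virtual fiber group of the closed $3$-manifold $P/G_P$.

Finally, let $\mu$ be an $H$-invariant density. By Lemma \ref{mass}, its mass function descends to a positive superharmonic function on $P/J$. This manifold is finitely covered by an infinite cyclic cover of a closed manifold, so it has linear volume growth, and the function is constant. By Lemma \ref{mass} again, the support of $\mu$ is $\partial P$. Therefore $H\subset G_P$. As $H$ is finitely generated and not convex cocompact, it is a virtual fiber group of $P/G_P$.
\end{proof}

\appendix
\section{Functions of Bounded Energy}\label{appendix}

This appendix contains the proof of Proposition \ref{energy}. Let $Z$ and $\mu$ be as in its statement, write $\sigma=\sigma^\mu$, and take $R,\psi_1,\ldots,\psi_q$ from Lemma \ref{test}. Constants denoted by $C$ depend only on $n,\CK,\epsilon$ and on any parameters shown.

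Divide $Z$ into the \emph{layers}
$$Z_l=\{z\in Z \ : \ 2^{-l-1}<t_z\leq2^{-l}\},\qquad l\in\BZ.$$
Since $Z$ is $\epsilon$-separated, for all $\xi\in\BR^{n-1}$, $l\in\BZ$ and $A>0$ we have
\begin{equation}\label{packing}
\#\{z\in Z_l \ : \ |\xi_z-\xi|\leq A2^{-l}\}\leq C(A).
\end{equation}
In particular, the balls $B_z=B(\xi_z,Rt_z)$ of any one layer have bounded overlap. For $z\in Z$, the density $\nu_z=A_z\mu/w(z)$ lies in $\CK$. So \eqref{rescale}, \eqref{upper} and Lemma \ref{test} give
\begin{equation}\label{shadow}
C^{-1}t_z^2\,w(z)\leq\sigma(B_z)\leq C\,t_z^2\,w(z).
\end{equation}
Set $\psi_{z,k}(\xi)=\psi_k((\xi-\xi_z)/t_z)$, which is supported in $B_z$. For a compactly supported smooth function $f$ on $\BR^{n-1}$, let
$$\CE(f)=\int|\nabla f|^2\,d\sigma .$$

Fix a smooth function $f_0$ that equals $1$ on the closed unit ball and is supported in $B(0,2)$. Given a small $\kappa>0$, define inductively, for $l\geq0$ and $z\in Z_l$,
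$$c_{z,k}=-\frac{\kappa}{w(z)}\int\langle\nabla f_l,\nabla\psi_{z,k}\rangle\,d\sigma,\qquad
u_z=\sum_{k=1}^qc_{z,k}\,\psi_{z,k},$$
and then
$$f_{l+1}=f_l+\sum_{z\in Z_l}u_z .$$
Each $f_l$ has compact support, and the last sum has finitely many nonzero terms. Write $c_z=(c_{z,1},\ldots,c_{z,q})$. For $l<0$ and $z\in Z_l$, set $f_l=0$ and $c_z=0$. The function we are after is
$$F(z)=f_l(\xi_z)\qquad\text{for } z\in Z_l.$$

\begin{lemma}[Descent]\label{descent}
There is $\kappa=\kappa(n,\CK,\epsilon)>0$ such that $\sup|f_l-f_0|\leq\frac18$ for all $l\geq0$ and
$$\sum_{z\in Z}w(z)\,|c_z|^2\leq C\,w(o).$$
\end{lemma}

\begin{proof}
Let $S_l=\sum_{z\in Z_l}w(z)|c_z|^2$. By \eqref{shadow} we have $\CE(u_z)\leq Cw(z)|c_z|^2$. Bounded overlap then gives $\CE(f_{l+1}-f_l)\leq C_1S_l$, with $C_1$ independent of $\kappa$. The definition of $c_{z,k}$ gives
$$\int\langle\nabla f_l,\nabla(f_{l+1}-f_l)\rangle\,d\sigma=-\frac{S_l}{\kappa}.$$
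So if $\kappa\leq1/C_1$, then $\CE(f_{l+1})\leq\CE(f_l)-S_l/\kappa$. Summing over $l$ and using \eqref{upper}, we get $\sum_lS_l\leq\kappa\,\CE(f_0)\leq Cw(o)$.

Next, \eqref{shadow} shows that $|c_z|\leq C\kappa\,t_z\Lip(f_l)$ for $z\in Z_l$. By bounded overlap there is $C_2$, independent of $\kappa$, with
$$\Lip(f_{l+1})\leq(1+C_2\kappa)\Lip(f_l),\qquad\sup|f_{l+1}-f_l|\leq C_2\kappa\,2^{-l}\Lip(f_l).$$
If $C_2\kappa\leq\frac12$, it follows that
$$\sup|f_l-f_0|\leq C_2\kappa\Lip(f_0)\sum_{i\geq0}(3/4)^i,$$
and this is at most $\frac18$ when $\kappa$ is small.
\end{proof}

Fix this $\kappa$. Part (1) of Proposition \ref{energy} now follows. If $|z|\leq1$, then $z$ lies in a layer $l\geq0$ and $f_0(\xi_z)=1$. If $|z|\geq4$, then either $z$ lies in a negative layer or $f_0(\xi_z)=0$.

For part (2), we must show that the coefficients $c_z$ control the first derivatives of the $f_l$. The errors will come from second derivatives, which we estimate first. It is convenient to treat $f_0$ as one more correction. Introduce an index $*$, assigned to layer $-1$, with
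$$\xi_*=0,\quad t_*=1,\quad w(*)=w(o),\quad u_*=f_0,\quad|c_*|=1,$$
and let $Y=\{*\}\cup Z_0\cup Z_1\cup\cdots$. For every $l\in\BZ$, the function $f_l$ is the sum of the $u_y$ over those $y\in Y$ in layers less than $l$. Each $u_y$ is supported in $B(\xi_y,Rt_y)$, and
\begin{equation}\label{derivs}
|u_y|\leq C|c_y|,\qquad|\nabla^2u_y|\leq C|c_y|\,t_y^{-2}.
\end{equation}
Given $A\geq1$, $y\in Y$ and $z\in Z$, write $z\prec_Ay$ if $t_z\leq At_y$ and $|\xi_z-\xi_y|\leq At_y$. Set
$$Q_A(z)=\sum_{y\,:\,z\prec_Ay}|c_y|\Big(\frac{t_z}{t_y}\Big)^2 .$$

\begin{lemma}[Second Order Terms]\label{schur}
We have $\sum_{z\in Z}w(z)\,Q_A(z)^2\leq C(A)\,w(o)$.
\end{lemma}

\begin{proof}
For fixed $z$, each layer contains at most $C(A)$ indices $y$ with $z\prec_Ay$, by \eqref{packing}. So the sum of $t_z/t_y$ over all such $y$ is at most $C(A)$, and the Cauchy--Schwarz inequality gives
$$Q_A(z)^2\leq C(A)\sum_{y\,:\,z\prec_Ay}|c_y|^2\Big(\frac{t_z}{t_y}\Big)^3 .$$
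Now fix $y$ and $l$. The balls $B_z$ with $z\in Z_l$ and $z\prec_Ay$ have bounded overlap and lie in $B(\xi_y,A(1+R)t_y)$. By \eqref{shadow} and \eqref{upper},
$$\sum_{z\in Z_l,\ z\prec_Ay}w(z)\,t_z^2\leq C(A)\,w(y)\,t_y^2 .$$
Multiply by $2^{-l}/t_y^3$ and sum over the layers with $2^{-l-1}<At_y$. This gives
$$\sum_{z\,:\,z\prec_Ay}w(z)\Big(\frac{t_z}{t_y}\Big)^3\leq C(A)\,w(y).$$
Hence $\sum_zw(z)Q_A(z)^2\leq C(A)\sum_{y\in Y}w(y)|c_y|^2$, and Lemma \ref{descent} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}(2)]
Let $z\in Z_l$ and $A\geq1$. An index $y$ that contributes to $f_l$ has $t_y\geq t_z$. If the support of $u_y$ also meets $B(\xi_z,At_z)$, then $z\prec_{R+A}y$. So by \eqref{derivs},
\begin{equation}\label{hessian}
t_z^2\,|\nabla^2f_l|\leq C\,Q_{R+A}(z)\qquad\text{on } B(\xi_z,At_z).
\end{equation}

Set $v_z=t_z\nabla f_l(\xi_z)$. If $l\geq0$, then \eqref{rescale} lets us rewrite the definition of $c_{z,k}$ as
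$$c_{z,k}=-\kappa\int\big\langle t_z\nabla f_l(\xi_z+t_z\zeta),\nabla\psi_k(\zeta)\big\rangle\,d\sigma^{\nu_z}(\zeta).$$
The integral is over $B(0,R)$, whose $\sigma^{\nu_z}$-measure is at most $(1+R^2)^2$. On this ball, \eqref{hessian} shows that $t_z\nabla f_l(\xi_z+t_z\zeta)$ differs from $v_z$ by at most $CQ_{2R}(z)$. Since $\nu_z\in\CK$, inequality \eqref{detect} yields
\begin{equation}\label{gradient}
|v_z|\leq C\big(|c_z|+Q_{2R}(z)\big).
\end{equation}
This also holds when $l<0$, for then $v_z=0$.

Now suppose that $z'\in Z_{l'}$ and $d(z,z')\leq L$. Then $|\xi_{z'}-\xi_z|\leq e^Lt_z$ and $|l-l'|\leq C(L)$. Write
$$F(z')-F(z)=\big(f_l(\xi_{z'})-f_l(\xi_z)\big)+\big(f_{l'}(\xi_{z'})-f_l(\xi_{z'})\big).$$
By Taylor's theorem and \eqref{hessian}, the first term has absolute value at most $C(L)\big(|v_z|+Q_{R+e^L}(z)\big)$. The second is, up to sign, a sum of values $u_y(\xi_{z'})$ with $y$ in the layers between $l$ and $l'$. For these $y$, the ratio $t_y/t_z$ is bounded above and below in terms of $L$. So there is $A=A(L)\geq 2R+e^L$ such that $z\prec_Ay$ whenever $u_y(\xi_{z'})\neq0$, and by \eqref{derivs} the second term has absolute value at most $C(L)Q_A(z)$. Together with \eqref{gradient}, this gives
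$$|F(z')-F(z)|\leq C(L)\big(|c_z|+Q_A(z)\big).$$
Each $z\in Z$ has at most $C(L)$ points of $Z$ within distance $L$. Squaring, multiplying by $w(z)$ and summing, we obtain the required bound from Lemmas \ref{descent} and \ref{schur}.
\end{proof}

\end{document}
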